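\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\bA}{\mathbf A}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Mat}{Mat}
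\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Genus-free Betti bounds for spaces of curves on varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth projective curve and let $X\subseteq\PP^n$ be cut out by equations of degree at most $d$. We prove that, for every $e\ge1$, the space of degree $e$ morphisms $C\to X$ has total compactly supported Betti number at most $(2^{15}d)^{240ne}$. The bound does not involve the genus of $C$, holds in every characteristic, and remains valid when the equations have coefficients in the function field of $C$. In that generality it is optimal for $2\le d\le n$, up to an absolute factor in the exponent. The proof applies a tensor power argument to a binary tree of pencils, whose dimensions are controlled by Castelnuovo's bound.
\end{abstract}
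\maketitle

\part*{Introduction}

When points on a space of curves are counted with the trace formula, the cohomology in low degrees is usually controlled by weights together with a bound for the total Betti number. To be useful, that bound has to be exponential in the degree of the curves. Sawin and Shusterman proved such a bound for rational curves \cite[Theorem B.1]{DLTT25}. Feng and Hase-Liu \cite[Theorem A]{FHL26} extended it to a source curve of genus $g$. They showed that if $X\subseteq\PP^n$ is defined by equations of degrees $d_1,\dots,d_s$, then the morphisms of degree $e\ge\max(1,2g-1)$ form a space of total Betti number at most $K^e$, where $K=K(g;n,d_1,\dots,d_s)$. Their constant comes from a Noetherian induction over moduli of curves. It is ineffective, and their method gives no control of its growth with $g$.

We show that the genus can be removed altogether, from the constant and from the range of degrees. The constant becomes explicit, and the target may vary over the curve.

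Let $k$ be an algebraically closed field, let $C/k$ be a smooth projective connected curve, and put $F=k(C)$. Let $\Mor_e(C,\PP^n)$ be the space of morphisms $f\colon C\to\PP^n$ with $\deg f^*\cO(1)=e$. For a closed subset $X\subseteq\PP^n_F$, we denote by
\[
 \Mor_e(C,X)\subseteq\Mor_e(C,\PP^n)
\]
the locus of those $f$ whose associated $F$-point lies in $X$. It is closed (Lemma \ref{lem:matrices}). If $X$ is defined over $k$, this is the usual morphism space with its reduced structure. In general, it is a space of sections of a family over $C$ with generic fibre $X$. For a variety $V/k$, write $b_c(V)=\sum_i\dim H^i_c(V,\Ql)$.

\begin{maintheorem}[Genus-free Betti bounds]\label{thm:A}
Let $n,d\ge1$. Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $C/k$ any smooth projective connected curve. Let $X\subseteq\PP^n_{k(C)}$ be cut out set-theoretically by homogeneous polynomials of degree at most $d$. Then for every $e\ge1$,
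\[
 b_c\bigl(\Mor_e(C,X)\bigr)\le(2^{15}d)^{240\,ne}.
\]
\end{maintheorem}

Other ground fields are covered by base change. Neither the number of equations nor the height of their coefficients enters the bound. The most delicate case is that of $e$ much smaller than $g$, where the morphism space is governed by the special linear series on $C$.

We have not optimized the numerical constants. The shape of the bound, however, cannot be improved when $2\le d\le n$.

\begin{maintheorem}[Sharpness]\label{thm:B}
Let $2\le d\le n$ and $e\ge1$. For every algebraically closed field $k$, there is a closed subset $X\subseteq\PP^n_{k(t)}$, cut out by homogeneous polynomials of degree at most $d$, with
\[
 b_c\bigl(\Mor_e(\PP^1,X)\bigr)\ge d^{\,ne/4}.
\]
\end{maintheorem}

Thus, for $2\le d\le n$, the logarithm of the largest possible total Betti number has order exactly $ne\log d$. We do not determine the optimal dependence on $d$ when $d$ is much larger than $n$.

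The targets in Theorem \ref{thm:B} are not constant, but exponential growth in $e$ already occurs for the target $\PP^1$. A general complex curve of genus $2e-2$ carries exactly $\frac1e\binom{2e-2}{e-1}$ pencils of degree $e$, all without base points \cite[Chapter V]{ACGH}. Theorem \ref{thm:A} shows that this kind of growth is the worst possible on any curve.

\begin{maincor}\label{cor:C}
If a smooth projective connected curve over an algebraically closed field has only finitely many base point free pencils of degree $e$, then it has at most $2^{3600e}$ of them.
\end{maincor}

\subsection*{Related work}
The closest earlier result is \cite[Theorem A]{FHL26}. Tanimoto \cite[Section 2.3]{Tan26} deduced from it a bound for spaces of sections, with a constant depending on the curve and on the family. Both papers apply these bounds to Manin's conjecture for quartic del Pezzo surfaces. Theorem \ref{thm:A} makes the Betti estimate used in \cite{FHL26} explicit and independent of the genus, but we do not otherwise address that application.

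Several of our tools are borrowed. Replacing base point freeness by an equation $\sum s_ih_i=\sigma$ is a form of Jouanolou's device \cite{Jou73}, and it is used in \cite{FHL26}. Bounding Betti numbers through Euler characteristics of linear sections goes back to Katz \cite{Katz01}. Our complexity $\gamma$ is a variant of the one in Sawin's quantitative sheaf theory \cite{SFFK23}, where Jordan--H\"older factors are also controlled. Lemma \ref{lem:special} is a form of the specialization principle of Wan and Zhang \cite[Lemma 3.1]{WZ25}. Repeated application of the Castelnuovo--Severi inequality to a compositum is a familiar argument; see for instance \cite[Lemma 2.2]{FW25}.

\subsection*{Conventions}
A variety is a reduced separated scheme of finite type over $k$, possibly reducible. Complexes lie in $D^b_c(-,\Ql)$, and complexes on closed subvarieties are extended by zero. We write $b_c(V,\cK)=\sum_i\dim H^i_c(V,\cK|_V)$. We freely use the K\"unneth formula, the excision sequence, and the invariance of $b_c$ under pullback to an \emph{affine bundle}, by which we mean a torsor under a vector bundle of constant rank. For a divisor $D$ on $C$, we regard $H^0(D)=H^0(C,\cO(D))$ as a subspace of $F$.

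\part{The upper bound}

\section{Outline of the proof}

A morphism $C\to\PP^n$ can be recorded by a rank one matrix whose entries are sections of a fixed line bundle of degree $O(e+g)$. The matrices recording a given morphism form an affine space. This description avoids the Jacobian, and together with general Betti bounds for affine varieties it leads to an estimate $K^{e+g}$. The difficulty is to do better when $g$ is much larger than $e$, since we still need about $g$ coordinates.

We let $q\approx g/e$ morphisms share this cost. By the K\"unneth formula, it is enough to bound the total Betti number of the $q$-th power of the morphism space by $K^{qe}$. To each of the $q$ morphisms we attach a rational function of degree $e$, and we add these functions in pairs along a binary tree. The function at the root has degree about $g$. A function at depth $j$ has degree about $g/2^j$, and its two summands lie in the Riemann--Roch space of its polar divisor. By Castelnuovo's bound, that space has dimension $O(g/4^j)$. So the $2^j$ functions at depth $j$ have only $O(g/2^j)$ degrees of freedom in total, although we use $O(2^jg)$ coordinates to write them down. Passing to the next depth is a linear problem, and it costs a binomial coefficient of size $\exp(O((j+1)g/2^j))$. The product of these costs is $\exp(O(g))$, as required.

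There are two obstacles. First, Castelnuovo's bound is too weak for functions pulled back from a curve of small genus. In Section \ref{sec:reduction} we show that all such functions come from a single quotient of $C$, which we handle by induction on $e$. Second, poles may cancel when functions are added, so the description by a tree is valid only on an open set. In Section \ref{sec:local}, using the tools of Section \ref{sec:prelim}, we show that Betti numbers can be bounded from a presentation which is valid only near a certain finite set of points. Section \ref{sec:model} constructs the matrix model, Section \ref{sec:tree} constructs the tree, and Section \ref{sec:together} carries out the final estimate.

\section{Preliminaries}\label{sec:prelim}

Besides the formalism of \cite{BBD}, we use the following facts about perverse sheaves.
\begin{enumerate}[(P1)]
\item If $f$ is affine, then $Rf_!$ is left t-exact. In particular, a perverse sheaf on an affine variety has no compactly supported cohomology in negative degrees. Restriction to the zero locus of one function has perverse amplitude $[-1,0]$. See \cite[Section 4.1]{BBD}.
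\item If $V$ has pure dimension $w$ and is cut out by $N-w$ equations in an open subset of $\Aff^N$, then $\Ql[w]$ is perverse on $V$ \cite[Lemma III.6.5]{KW01}.
\item Let $\cK$ be a complex on $\Aff^M$ and let $i\colon H\to\Aff^M$ be a general affine hyperplane. Then $i^!\cK\cong i^*\cK(-1)[-2]$. If $\cK$ is perverse, then so is $i^*\cK[-1]$, and the Gysin map
\[
 H^{m-2}_c(H,\cK)(-1)\to H^m_c(\Aff^M,\cK)
\]
is surjective for $m=1$ and bijective for $m\ge2$. The last assertion is the Verdier dual of Deligne's weak Lefschetz theorem \cite[Corollary A.5]{Katz93}; see also \cite[Lemma 3.3]{Bei87}.
\end{enumerate}

\subsection{An additive complexity}
Let $\Aff^M=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_M\supset\Lambda_{M+1}=\emptyset$ be a flag of affine subspaces, general with respect to the finitely many complexes under discussion. Let $j_i$ be the inclusion of $\Lambda_i\setminus\Lambda_{i+1}$ in $\Lambda_i$, and set
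\[
 \Phi_i(\cK)=R\Gamma_c\bigl(\Lambda_i,Rj_{i*}j_i^*(\cK|_{\Lambda_i})\bigr),\qquad
 \gamma(\cK)=\sum_{i=0}^M\sum_m\dim H^m\Phi_i(\cK).
\]
By generic base change, these dimensions do not depend on the general flag. For a closed subvariety $V$, we write $\gamma(V)$ for the value of $\gamma$ on its constant sheaf. By (P3) there is a distinguished triangle
\begin{equation}\label{eq:triangle}
 R\Gamma_c(\Lambda_{i+1},\cK)(-1)[-2]\to R\Gamma_c(\Lambda_i,\cK)\to\Phi_i(\cK)\to.
\end{equation}
The \emph{constituents} of $\cK$ are the Jordan--H\"older factors of $\bigoplus_m\pH^m(\cK)$, counted with multiplicity.

\begin{lemma}\label{lem:gamma}
Let $\cK$ be a complex and $\cF$ a perverse sheaf on $\Aff^M$.
\begin{enumerate}[(i)]
\item We have $b_c(\Aff^M,\cK)\le\gamma(\cK)\le2\sum_ib_c(\Lambda_i,\cK)$.
\item The number $\gamma(\cK)$ is the sum of the values of $\gamma$ on the constituents of $\cK$.
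\item We have $\gamma(\cF)=\sum_i|\chi_c(\Lambda_i,\cF)-\chi_c(\Lambda_{i+1},\cF)|$.
\item If $a(\cF)=\sum_i\dim H_c^{-i}(\Lambda_i,\cF)$, then $a(\cF)\le\gamma(\cF)\le2a(\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{eq:triangle}, the total dimension of each term is at most the sum of those of the other two. Summing over $i$ gives (i).

The complex $\cF|_{\Lambda_i}[-i]$ is perverse. So (P1), (P3) and \eqref{eq:triangle} show that $\Phi_i(\cF)$ is concentrated in degree $-i$, and this gives (iii). Since $\Phi_i$ is a triangulated functor, it also follows that $H^{m-i}\Phi_i(\cK)\cong H^{-i}\Phi_i(\pH^m\cK)$, and that $\dim H^{-i}\Phi_i$ is additive in short exact sequences of perverse sheaves. This proves (ii). Finally, (iv) follows from the exact sequence
\[
 0\to H_c^{-i}(\Lambda_i,\cF)\to H^{-i}\Phi_i(\cF)\to H_c^{-i-1}(\Lambda_{i+1},\cF)(-1).\qedhere
\]
\end{proof}

\subsection{Specialization}
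For a complex $\cP$ on $\Aff^M\times\Aff^1$, let $\cP_t$ be its restriction to $\Aff^M\times\{t\}$.

\begin{lemma}[Specialization]\label{lem:special}
If $\cP$ and $\cP_0[-1]$ are perverse, then $\gamma(\cP_0)\le2\gamma(\cP_t)$ for general $t$.
\end{lemma}

\begin{proof}
Choose a flag which is general for $\cP_0$ and for all but finitely many $\cP_t$. By (P1), the complex $\cP|_{\Lambda_i\times\Aff^1}[-i]$ lies in ${}^pD^{\ge0}$, and so does its compactly supported direct image on $\Aff^1$. The cohomology sheaf of this direct image in degree $-1$ therefore has no nonzero section supported at a point. Hence its stalk at $0$ is no larger than its general stalk. Its stalk at $t$ is $H_c^{-i}(\Lambda_i,\cP_t[-1])$. For general $t$, the complex $\cP_t[-1]$ is perverse and we obtain $a(\cP_0[-1])\le a(\cP_t[-1])$. Now apply Lemma \ref{lem:gamma}(iv).
\end{proof}

\begin{lemma}[Degenerating complete intersections]\label{lem:degenerate}
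Let $\mathcal V\subseteq\Aff^N\times\Aff^1$ be cut out by $N-w$ equations. Let $U\subseteq\mathcal V$ be the open set on which the fibres over $\Aff^1$ have local dimension $w$. There is a perverse sheaf $\cP$, supported on $\overline U$ and equal to $\Ql[w+1]$ on $U$, such that $\cP_0[-1]$ is perverse with support of dimension at most $w$.
\end{lemma}

\begin{proof}
The set $U$ has pure dimension $w+1$, and its fibre $U_0$ has pure dimension $w$. By (P2), the sheaves $\Ql[w+1]$ on $U$ and $\Ql[w]$ on $U_0$ are perverse. Let $\cP$ be the intermediate extension of the former. The perverse sheaf $\pH^0(\cP_0)$ is a quotient of $\cP$ which vanishes on $U$, so it is zero. By (P1), $\cP_0[-1]$ is perverse. No component of $U$ lies in a fibre, which gives the bound on the support.
\end{proof}

\subsection{General complete intersections}
Consider a product
\[
 \bA=\Aff^{N_0}\times\dots\times\Aff^{N_p},\qquad N_i\ge1,\qquad N=\textstyle\sum_iN_i.
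\]
We call the coordinates on the $i$-th factor the $i$-th \emph{block}. A polynomial is \emph{multi-affine} if it has degree at most one in each block. We compute $\gamma$ on $\bA$ through the affine Segre embedding, whose hyperplane sections are the zero loci of the multi-affine polynomials.

\begin{lemma}\label{lem:general}
Let $w_{-1}=0$, and suppose that $w_i\ge1$ and $r_i=N_i+w_{i-1}-w_i\ge0$ for $0\le i\le p$. Let $1\le\delta_i\le\delta$. For each $i$, take $r_i$ general polynomials in the blocks $0,\dots,i$, of degree at most $\delta_i$ in each of these blocks. Their common zero locus $V\subseteq\bA$ is smooth of pure dimension $w_p$, and
\[
 \gamma(V)\le2\delta^{w_p}\binom{2N+w_p}{w_p}\prod_{i=0}^p\delta_i^{r_i}\binom{N_i+w_{i-1}}{w_{i-1}}.
\]
\end{lemma}

\begin{proof}
Let $\overline V_i\subseteq\PP^{N_0}\times\dots\times\PP^{N_i}$ be defined by the equations of the first $i+1$ steps. It is cut out of $\overline V_{i-1}\times\PP^{N_i}$ by $r_i$ general members of a very ample linear system. By Bertini's theorem, it is smooth of dimension $w_i$ and transverse to all strata of the boundary. Its Segre degree is $\delta_i^{r_i}\binom{N_i+w_{i-1}}{w_{i-1}}$ times that of $\overline V_{i-1}$. So the product in the statement equals $\deg\overline V_p$.

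Let $V'$ be a general linear section of $V$ of dimension $u$. Its closure is again smooth and transverse to the boundary. Thus $\chi_c(V')$ is the top Chern number of the logarithmic tangent bundle, whose total Chern class is
\[
 \prod_i(1+\xi_i)^{N_i}\prod_{\epsilon}(1+\epsilon)^{-1}.
\]
Here the $\xi_i$ are the hyperplane classes, and $\epsilon$ runs over the classes of the $N-u$ equations of $V'$. Each $\xi_i$ and each $\epsilon$ is nef, and so is its difference from $\delta\sum_i\xi_i$. The coefficient of $x^u$ in $(1-x)^{-(2N-u)}$ is $\binom{2N-1}{u}$, so
\[
 |\chi_c(V')|\le\delta^u\binom{2N}{u}\deg\overline V_p.
\]
We conclude by Lemma \ref{lem:gamma}(iii) and the inequality $\sum_{u\le w}\binom{2N}{u}\le\binom{2N+w}{w}$.
\end{proof}

\section{Reduction to new morphisms}\label{sec:reduction}

Let $g$ be the genus of $C$. For a field $F'$ with $k\subsetneq F'\subseteq F$, of genus $g(F')$, put
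\[
 \mu(F')=[F:F']^2\,\bigl(g(F')+1\bigr).
\]

\begin{lemma}\label{lem:compositum}
For any two such fields, $\mu(F_1F_2)\le\max\{\mu(F_1),\mu(F_2)\}$.
\end{lemma}

\begin{proof}
We may assume that neither field contains the other, so that $u_i=[F_1F_2:F_i]\ge2$. Let $g_i=g(F_i)$ and $\rho=\max_iu_i^2(g_i+1)$. Then $\rho\ge u_1u_2$ and $u_ig_i\le\rho/u_i-u_i$. The Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti09}, which needs no separability hypothesis, states that
\[
 g(F_1F_2)\le u_1g_1+u_2g_2+(u_1-1)(u_2-1).
\]
It follows that
\[
 g(F_1F_2)+1\le\rho\Bigl(\frac1{u_1}+\frac1{u_2}\Bigr)+u_1u_2\Bigl(1-\frac1{u_1}-\frac1{u_2}\Bigr)\le\rho.
\]
Now multiply by $[F:F_1F_2]^2$.
\end{proof}

If some $F'$ has $\mu(F')\le g$, let $F^\flat$ be one of least index in $F$. By Lemma \ref{lem:compositum}, it contains every $F'$ with $\mu(F')\le g$. If there is no such field, let $F^\flat=k$. Since $\mu(F)=g+1$, we always have $F^\flat\ne F$.

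\begin{definition}
A nonconstant morphism $C\to\PP^n$ is \emph{old} if the corresponding point of $\PP^n(F)$ lies in $\PP^n(F^\flat)$, and \emph{new} otherwise.
\end{definition}

Suppose that $F^\flat\ne k$, and let $C\to C^\flat$ be the corresponding cover, of degree $\nu\ge2$. By flat descent, a family of morphisms from $C$ descends to $C^\flat$ exactly when its two pullbacks to $C\times_{C^\flat}C$ agree. This is a closed condition. Therefore pullback is a closed immersion
\begin{equation}\label{eq:old}
 \Mor_{e/\nu}(C^\flat,\PP^n)\hookrightarrow\Mor_e(C,\PP^n)
\end{equation}
whose image is the locus of old morphisms. The source is understood to be empty if $\nu\nmid e$. In all cases, being new is an open condition.

\begin{lemma}\label{lem:castelnuovo}
Let $L$ be a base point free line bundle of degree $m$ on $C$, having two sections whose ratio is not in $F^\flat$. Then $h^0(L)-1\le m^2/(g+1)$.
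\end{lemma}

\begin{proof}
Let $r=h^0(L)-1$. Let $F'$ be the function field of the image of $C$ in $\PP^r$, and put $g'=g(F')$. The image has degree $m'=m/[F:F']\ge r$. We claim that $r(g'+1)\le m'^2$. This is clear if $r=1$, since then $g'=0$.

For $r\ge2$ we use Castelnuovo's bound, which holds for integral nondegenerate curves in every characteristic \cite[Corollary 2.8]{Rat87}. Writing $m'-1=a(r-1)+\varepsilon$ with $0\le\varepsilon<r-1$, it gives
\[
 g'\le\binom a2(r-1)+a\varepsilon\le\frac{(m'-1)^2}{2(r-1)}.
\]
Hence $r(g'+1)\le(m'-1)^2+m'\le m'^2$.

The claim says that $r\mu(F')\le m^2$. Since $F'\not\subseteq F^\flat$, we have $\mu(F')\ge g+1$.
\end{proof}

\begin{theorem}[The bound for new morphisms]\label{thm:new}
In the setting of Theorem \ref{thm:A}, the open set $\cM\subseteq\Mor_e(C,X)$ of new morphisms satisfies $b_c(\cM)\le(2^{14}d)^{240ne}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A} assuming Theorem \ref{thm:new}]
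Put $K=(2^{15}d)^{240n}$, so that $b_c(\cM)\le K^e/2$. We use induction on $e$, for all $C$ and $X$ at once. If there are no old morphisms of degree $e$, as is the case for $e=1$, there is nothing more to prove.

Otherwise, expand the coefficients of the equations of $X$ in a basis of $F$ over $F^\flat$. This gives equations of degree at most $d$ for a closed subset $X^\flat\subseteq\PP^n_{F^\flat}$, with $X^\flat(F^\flat)=X(F)\cap\PP^n(F^\flat)$. By \eqref{eq:old}, the complement of $\cM$ is isomorphic to $\Mor_{e/\nu}(C^\flat,X^\flat)$. Excision and the induction hypothesis give
\[
 b_c(\Mor_e(C,X))\le K^e/2+K^{e/2}\le K^e.\qedhere
\]
\end{proof}

\section{Betti bounds from local presentations}\label{sec:local}

The next proposition has two features that we need. Its hypotheses have to be checked only near a finite set, which is known before the presentation is chosen. Moreover, the numbers of variables enter only through expressions of the form $(1+N/w)^{O(w)}$, where $w$ is a local dimension.

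\begin{prop}\label{prop:local}
Let $W\subseteq\Aff^M$ be a nonempty closed subvariety. There is a finite set $\Sigma\subseteq W(k)$ with the following property.

Let $\bA=\Aff^{N_0}\times\dots\times\Aff^{N_p}$ have dimension $N$. Let $Z\subseteq\bA$ be a closed subvariety and $\pi\colon\bA\to\Aff^M$ a morphism, both defined by polynomials of total degree at most $\delta$, where $\delta\ge1$. Let $w_0,\dots,w_p$ be positive integers. Assume that:
\begin{enumerate}[(i)]
\item $\pi$ maps an open subset $Z^\circ\subseteq Z$ isomorphically onto an open neighbourhood of $\Sigma$ in $W$;
\item for each $i$, the image of $Z$ in $\Aff^{N_0}\times\dots\times\Aff^{N_i}$ lies in a closed subset $Z_i$ which is defined by multi-affine polynomials and has dimension at most $w_i$ at the image of each point of $\Sigma'=Z^\circ\cap\pi^{-1}(\Sigma)$.
\end{enumerate}
Then
\[
 b_c(W)\le\bigl(25\,\delta\,(1+N/w_p)\bigr)^{3w_p}\prod_{i=1}^p\binom{N_i+w_{i-1}}{w_{i-1}}.
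\]
\end{prop}

\begin{proof}
Choose $\Sigma$ so that it meets the support of every constituent of the constant sheaf $\mathbb Q_{\ell,W}$.

\emph{Step 1: a complete intersection near $\Sigma'$.}
The asserted bound increases with each $w_i$. After replacing $Z_i$ successively by $Z_i\cap(Z_{i-1}\times\Aff^{N_i})$ and lowering $w_i$, we may assume that $r_i=N_i+w_{i-1}-w_i\ge0$, where $w_{-1}=0$. Put $w=w_p$ and
\[
 B=4^w\delta^{2w+1}\binom{2N+4w+2}{2w}\prod_{i=1}^p\binom{N_i+w_{i-1}}{w_{i-1}}.
\]

For $i=0,\dots,p$ in turn, choose $r_i$ general linear combinations of the equations of $Z_i$. An irreducible set of dimension greater than $w_i$ through the image of a point of $\Sigma'$ is not contained in $Z_i$. So each new equation lowers the local dimension at these points by one, and after step $i$ this dimension is $w_i$. We obtain a tuple $G$ of $N-w$ polynomials which vanish on $Z$, and whose zero locus has dimension $w$ at each point of $\Sigma'$.

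Let $\widetilde G$ be a general tuple as in Lemma \ref{lem:general}, with all $\delta_i=1$. Consider the family
\[
 V_t=\{(1-t)G+t\widetilde G=0\}.
\]
For general $t$, Lemma \ref{lem:general} applies to $V_t$ and gives $\gamma(V_t)\le2B$. Let $\cP$ be the sheaf that Lemma \ref{lem:degenerate} attaches to this family, and put $\cF=\cP_0[-1]$. The support $S$ of $\cF$ has dimension at most $w$, and $\cF|_Z\cong\Ql[w]$ near $\Sigma'$. By Lemmas \ref{lem:gamma}(i) and \ref{lem:special},
\begin{equation}\label{eq:4B}
 b_c(\bA,\cF)\le4B.
\end{equation}

\emph{Step 2: further equations.}
We claim that every closed set $Z'\subseteq\bA$ defined by polynomials of degree at most $\delta$ satisfies
\begin{equation}\label{eq:12B}
 b_c(Z',\cF)\le12B.
\end{equation}
Since $\dim S\le w$, there are linear combinations $H_0,\dots,H_w$ of these polynomials with no common zero on $S\setminus Z'$. The hypersurface
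\[
 \mathcal J=\Bigl\{\sum_{i=0}^wy_iH_i=1\Bigr\}\subseteq\bA\times\Aff^{w+1}
\]
is an affine bundle of rank $w$ over $\bA\setminus\{H_0=\dots=H_w=0\}$. Let $\cP'$ be the pullback of $\cP$ to $\mathcal J\times\Aff^1$, shifted by $[w]$. Then $\cP'$ and $\cP'_0[-1]$ are perverse. We treat $\Aff^{w+1}$ as one more block. For general $t$, Lemmas \ref{lem:gamma}(i) and \ref{lem:special} give
\[
 b_c(\bA\setminus Z',\cF)=b_c(\mathcal J,\cP'_0)\le2\gamma(V'_t),\qquad V'_t=\mathcal J\cap(V_t\times\Aff^{w+1}).
\]

Fix such a $t$. The variety $V'_t$ is empty or a complete intersection of pure dimension $2w$. Deform its equations linearly to general ones, allowing the last equation to have degree $\delta$ in every block. For this family, the special fibre of the sheaf in Lemma \ref{lem:degenerate} is a shift of the constant sheaf on $V'_t$. Lemma \ref{lem:general} bounds $\gamma$ of the general fibre by $2B$, since the extra block contributes $\delta\binom{2w+1}{w}\le4^w\delta$ to the product. Thus $\gamma(V'_t)\le4B$ by Lemma \ref{lem:special}, and $b_c(\bA\setminus Z',\cF)\le8B$. Together with \eqref{eq:4B} and excision, this proves \eqref{eq:12B}.

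\emph{Step 3: comparison of constituents.}
Let $\cK=R(\pi|_Z)_!(\cF|_Z)$. Shrink $Z^\circ$ around $\Sigma'$ so that $\cF|_{Z^\circ}\cong\Ql[w]$, and write $\pi(Z^\circ)=W\cap\Omega$ with $\Omega\subseteq\Aff^M$ open. Since $Z^\circ$ is proper over $\Omega$, it is closed as well as open in $Z\cap\pi^{-1}(\Omega)$. Hence $\mathbb Q_{\ell,W}[w]|_\Omega$ is a direct summand of $\cK|_\Omega$.

A simple perverse sheaf whose support meets $\Omega$ has simple restriction to $\Omega$, and is determined by that restriction. By the choice of $\Sigma$, every constituent of $\mathbb Q_{\ell,W}$ therefore occurs in $\cK$ with at least the same multiplicity. The support of $\cK$ has dimension at most $w$, so it misses $\Lambda_i$ for $i>w$. Lemma \ref{lem:gamma}(i), (ii) and \eqref{eq:12B} now give
\[
 b_c(W)\le\gamma(W)\le\gamma(\cK)\le2\sum_{i=0}^wb_c\bigl(Z\cap\pi^{-1}(\Lambda_i),\cF\bigr)\le24(w+1)B.
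\]
To finish, note that $24(w+1)\le48^w$, that $\binom{2N+4w+2}{2w}\le(9(1+N/w))^{2w}$, and that $48\cdot4\cdot81\le25^3$.
\end{proof}

\section{A matrix model for the morphism space}\label{sec:model}

We now begin the proof of Theorem \ref{thm:new}. Let $J\ge0$ be the least integer with $2^Je>g$, and put
\[
 q=2^J,\qquad E=qe.
\]

\subsection{Dimension estimates}

\begin{lemma}\label{lem:dim}
Let $m\ge e$.
\begin{enumerate}[(i)]
\item A line bundle $L$ of degree $m$ as in Lemma \ref{lem:castelnuovo} has $h^0(L)\le4m^2/E$.
\item For any $r\ge1$, the locus of new morphisms in $\Mor_m(C,\PP^r)$ has dimension at most $16rm^2/E$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $J>0$, then $E\le2g$, and Lemma \ref{lem:castelnuovo} gives $h^0(L)-1\le2m^2/E$. If $J=0$, then $h^0(L)-1\le m\le m^2/E$. Since $h^0(L)\ge2$, part (i) follows.

For (ii), let $f$ be new and let $L=f^*\cO(1)$. We may assume that $f^*x_0\ne0$. The sections $x_0\,dx_i-x_i\,dx_0$ of $\Omega^1_{\PP^r}(2)$ then give an injection $f^*T_{\PP^r}\to(L^{\otimes2})^{\oplus r}$. Applying (i) to $L^{\otimes2}$ bounds the dimension of the tangent space $H^0(f^*T_{\PP^r})$.
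\end{proof}

\subsection{Rank one matrices}
Fix an effective divisor $\Delta$ of degree $4E$ and put $A=H^0(\Delta)$. Since $E>g$, we can choose $\sigma',\sigma''\in A$ with no common zero as sections of $\cO(\Delta)$. Let $\Mat$ be the $k$-vector space of $(n+1)\times(2n+2)$ matrices $P=(P'\,|\,P'')$ with entries in $A$, where $P'$ and $P''$ are square. Let $\cR\subseteq\Mat$ be defined by the vanishing of all $2\times2$ minors and by
\begin{equation}\label{eq:traces}
 \tr P'=\sigma',\qquad\tr P''=\sigma''.
\end{equation}
A matrix $P\in\cR$, viewed as a map $\cO^{2n+2}\to\cO(\Delta)^{n+1}$, has rank exactly one at every point of $C$. Its image defines a morphism $f_P\colon C\to\PP^n$. This construction works in families, so the locus $\cR_e$ where $\deg f_P=e$ is open and closed in $\cR$.

\begin{lemma}\label{lem:matrices}
The map $P\mapsto f_P$ makes $\cR_e$ an affine bundle over $\Mor_e(C,\PP^n)_{\rm red}$, whose fibres are affine subspaces of $\Mat$. The preimage of $\Mor_e(C,X)$ is cut out in $\cR_e$ by polynomials of degree at most $d$; in particular, $\Mor_e(C,X)$ is closed. The preimage of the old locus is cut out by quadrics.
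\end{lemma}

\begin{proof}
Let $f$ be given by a column $s$ of sections of $L=f^*\cO(1)$. The matrices with $f_P=f$ are the products $P=sh$, where $h=(h'\,|\,h'')$ is a row of sections of $L^{-1}(\Delta)$ with $h's=\sigma'$ and $h''s=\sigma''$. Two general linear combinations of the entries of $s$ have no common zero, so they give an exact sequence
\[
 0\to L^{-2}(\Delta)\to L^{-1}(\Delta)^{\oplus2}\to\cO(\Delta)\to0.
\]
All the line bundles here have degree at least $2E>2g-2$. Hence the spaces $H^0(L^{-1}(\Delta))$ form a vector bundle as $f$ varies, and the map $h'\mapsto h's$ onto $A$ is surjective. The admissible rows $h$ thus form an affine bundle. Forming $sh$, and factoring $P$ through its image, are mutually inverse operations in families. This proves the first assertion.

The morphism $f_P$ lies in $\Mor_e(C,X)$ exactly when each equation of $X$ vanishes on each column of $P$. Expanding these identities in a $k$-basis of $F$ gives polynomials of degree at most $d$ on $\Mat$.

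Finally, $f_P$ is old exactly when any two entries $a,b$ of the same column are linearly dependent over $F^\flat$. This means that $a\otimes b-b\otimes a=0$ in $F\otimes_{F^\flat}F$, which is a system of quadratic equations over $k$.
\end{proof}

\subsection{A closed model of small dimension}
We may assume that $\cM\ne\emptyset$. Put $\omega=\lfloor16ne^2/E\rfloor$. Lemma \ref{lem:dim} gives $\dim\cM\le\omega$ and $2\le4e^2/E$. Therefore
\begin{equation}\label{eq:omega}
 q\omega\le16ne,\qquad q\le2e.
\end{equation}

We first shrink the fibres of $\cR_e$. Let $\rho$ be their dimension. If $\rho>\omega$, consider linear maps $\lambda\colon\Mat\to k^{\rho-\omega}$. Those which fail to be surjective on a given fibre have codimension $\omega+1>\dim\cM$. So we can choose $\lambda$ to be surjective on every fibre over $\cM$. If $\rho\le\omega$, take $\lambda=0$. Let $\Pi\subseteq\Mat$ be the affine subspace defined by \eqref{eq:traces} and $\lambda=0$. Then
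\[
 Y_1=\{P\in\cR_e\cap\Pi:f_P\in\cM\}
\]
is an affine bundle over $\cM$ of rank at most $\omega$.

Since $\dim Y_1\le2\omega$, there are linear combinations $Q_0,\dots,Q_{2\omega}$ of the quadrics in Lemma \ref{lem:matrices} with no common zero on $Y_1$. Let $\widehat Y\subseteq\Mat\times\Aff^{2\omega+1}$ be the closed set of pairs $(P,\tau)$ such that
\begin{itemize}
\item $P\in\cR\cap\Pi$,
\item the equations of $X$ vanish on the columns of $P$, and
\item $\sum_i\tau_iQ_i(P)=1$.
\end{itemize}
Let $Y$ be the open and closed subset of $\widehat Y$ where $\deg f_P=e$. It is an affine bundle over $Y_1$. We have thus obtained a closed subvariety $Y$ of an affine space with
\begin{equation}\label{eq:kunneth}
 b_c(Y^q)=b_c(\cM)^q.
\end{equation}

\section{A tree of pencils}\label{sec:tree}

Let $\Sigma\subseteq Y^q$ be the finite set that Proposition \ref{prop:local} attaches to $W=Y^q$. In this section we construct a presentation of $Y^q$ near $\Sigma$.

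The vertices of our tree are the words $v\in\{0,1\}^j$ with $0\le j\le J$. We write $|v|=j$, and we put $m_j=E/2^j$. The children of $v$ are $v0$ and $v1$. The $q$ leaves index the factors of $Y^q$. For a point $y=(P_v,\tau_v)_v$ of $Y^q$ and a leaf $v$, we write $f_v=f_{P_v}$.

\subsection{General choices}
For each leaf $v$, choose linear forms $\alpha_v,\beta_v$ on $k^{n+1}$. Consider the following open condition on $y\in Y^q$.
\begin{enumerate}
\item[$(*)$] The zero loci $D_v$ of the sections $f_v^*\alpha_v$ are pairwise disjoint divisors, and $f_v^*\beta_v$ has no zero on $D_v$.
\end{enumerate}
When it holds, put $\phi_v=f_v^*\beta_v/f_v^*\alpha_v\in F$ for each leaf. For the other vertices, put
\[
 \phi_v=\phi_{v0}+\phi_{v1},\qquad D_v=D_{v0}+D_{v1}.
\]
No poles cancel, so $\phi_v$ has polar divisor $D_v$, of degree $m_{|v|}$. On the locus where $(*)$ holds, $y\mapsto\phi_v$ is thus a morphism to $\Mor_{m_{|v|}}(C,\PP^1)$. We make three choices, in order.

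\begin{enumerate}[(1)]
\item Choose the linear forms so that, for every $y\in\Sigma$, condition $(*)$ holds and $\phi_v\notin F^\flat$ for all $v$. General forms satisfy $(*)$ because $\Sigma$ is finite. For fixed $\alpha$'s, the condition $\phi_v\in F^\flat$ defines a linear subspace in the space of $\beta$'s. This subspace is proper because the morphisms at the leaves are new.

\item For each $j$, choose a linear map $\theta_j\colon A\to k^{4E-m_j+1-g}$ which restricts to an isomorphism on $H^0(\Delta-D_v)$ whenever $y\in\Sigma$ and $|v|=j$. Then choose general vectors $\kappa_j,\kappa_j'$ in its target. The line bundle $\cO(\Delta-D_v)$ has degree at least $3E>2g$. So the preimages of $\kappa_j$ and $\kappa'_j$ in $H^0(\Delta-D_v)$ have no common zero as sections of this bundle.

\item Choose a set $T$ of $9E$ points of $C$, avoiding $\Delta$ and the zeros of the finitely many functions obtained as preimages in (2).
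\end{enumerate}

Let $R=k^T$, with pointwise multiplication. If $D$ is supported away from $T$ and $\deg D\le8E$, then restriction $H^0(D)\to R$ is injective. We use it to regard $H^0(D)$, and in particular $A$, as a subspace of $R$.

\subsection{Coordinates for a pencil}

\begin{lemma}\label{lem:kernel}
Let $c,c'\in A$, and assume that $c$ has no zero on $T$. Let $D$ be the largest effective divisor with $c,c'\in H^0(\Delta-D)$. Then
\[
 \{\psi\in R:\psi c\in A,\ \psi c'\in A\}=H^0(D).
\]
\end{lemma}

\begin{proof}
The inclusion $\supseteq$ is clear. Suppose that $\psi c=a$ and $\psi c'=a'$ with $a,a'\in A$. Then $ac'-a'c\in H^0(2\Delta)$ vanishes on $T$, so it is zero. The function $a/c$ restricts to $\psi$. Its poles are bounded by the zero divisors of both $c$ and $c'$, regarded as sections of $\cO(\Delta)$. Hence it lies in $H^0(D)$.
\end{proof}

Let $\cN_j\subseteq R^3$ be the variety of triples $(\psi,c,c')$ with
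\[
 c,\ c',\ \psi c,\ \psi c'\in A,\qquad\theta_j(c)=\kappa_j,\qquad\theta_j(c')=\kappa'_j.
\]
Let $\cU_j\subseteq\Mor_{m_j}(C,\PP^1)_{\rm red}$ be the set of functions $\phi\notin F^\flat$ whose polar divisor $D$ has the following properties:
\begin{itemize}
\item $\theta_j$ restricts to an isomorphism on $H^0(\Delta-D)$;
\item the preimages $c(\phi),c'(\phi)\in H^0(\Delta-D)$ of $\kappa_j,\kappa'_j$ have no common zero as sections of $\cO(\Delta-D)$;
\item the function $c(\phi)$ has no zero on $T$.
\end{itemize}
The spaces $H^0(\Delta-D)$ form a vector bundle as $\phi$ varies, so $\cU_j$ is open. By our choices, $\phi_v\in\cU_{|v|}$ for all $y\in\Sigma$ and all $v$.

\begin{lemma}\label{lem:node}
The map $\phi\mapsto(\phi|_T,c(\phi),c'(\phi))$ is an isomorphism from $\cU_j$ onto an open subset $\cN_j^\circ$ of $\cN_j$. We have $\dim\cN_j^\circ\le16m_j^2/E$, and a point of $\cN_j^\circ$ is determined by its first coordinate.
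\end{lemma}

\begin{proof}
Consider the open subset of $\cN_j$ on which $c$ has no zero on $T$, and the four entries of
\[
 \begin{pmatrix}c&c'\\ \psi c&\psi c'\end{pmatrix}
\]
have no common zero as sections of $\cO(\Delta)$. It contains the image of $\cU_j$. The determinant of this matrix lies in $H^0(2\Delta)$ and vanishes on $T$, so the matrix has rank one at every point of $C$. Its column space therefore defines a morphism from this open subset to the space of maps $C\to\PP^1$. The resulting function restricts to $\psi$, and its polar divisor is the common zero divisor of $c$ and $c'$. Let $\cN_j^\circ$ be the preimage of $\cU_j$. The two constructions are then inverse to each other.

The dimension bound is Lemma \ref{lem:dim}(ii). For the last assertion, two functions of degree at most $E$ which agree on $T$ are equal.
\end{proof}

\subsection{The equations}
We use the following blocks of variables.
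\[
\begin{array}{c|l|l}
\text{block }i&\text{variables}&N_i\\ \hline
2j\quad(0\le j\le J)&\psi_v\in R,\ \ |v|=j&9E\cdot2^j\\
2j+1\quad(0\le j\le J)&c_v,c'_v\in R,\ \ |v|=j&18E\cdot2^j\\
2J+2&\text{columns }s_v\in R^{n+1},\ \ |v|=J&9(n+1)Eq\\
2J+3&\text{rows }h_v\in R^{2n+2},\ \tau_v\in k^{2\omega+1},\ \ |v|=J&18(n+1)Eq+(2\omega+1)q
\end{array}
\]
Let $\bA$ be the corresponding product of affine spaces. Define $Z\subseteq\bA$ by the following conditions.
\begin{enumerate}[(E1)]
\item For every vertex $v$, we have $(\psi_v,c_v,c'_v)\in\cN_{|v|}$.
\item For every vertex $v$ which is not a leaf, we have $\psi_{v0}+\psi_{v1}=\psi_v$ and $\psi_{v0}c_v,\ \psi_{v0}c'_v\in A$.
\item For every leaf $v$, the entries of $s_vc_v$ and $s_vc'_v$ lie in $A$, and $\alpha_v(s_v)=1$ and $\beta_v(s_v)=\psi_v$.
\item For every leaf $v$, the matrix $s_vh_v$ has entries in $A$ and lies in $\Pi$.
\item For every leaf $v$, we have $(s_vh_v,\tau_v)\in\widehat Y$.
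\end{enumerate}
Fix a linear retraction $R\to A$. Applying it to the entries of $s_vh_v$ extends the map $(s_vh_v,\tau_v)_v$ from $Z$ to a quadratic morphism
\[
 \pi\colon\bA\to(\Mat\times\Aff^{2\omega+1})^q.
\]
Conditions (E1)--(E4) are given by multi-affine polynomials of total degree at most two. Condition (E5) is given by polynomials of degree at most $\max(2d,5)\le5d$.

\begin{lemma}\label{lem:iso}
Hypothesis (i) of Proposition \ref{prop:local} holds.
\end{lemma}

\begin{proof}
Let $O\subseteq Y^q$ be the open set on which $(*)$ holds and $\phi_v\in\cU_{|v|}$ for all $v$. It contains $\Sigma$. Define a morphism $\iota\colon O\to\bA$ by keeping the $\tau_v$ and setting
\[
 (\psi_v,c_v,c'_v)=(\phi_v,c(\phi_v),c'(\phi_v)),\qquad
 s_v=\Bigl(\frac{f_v^*x_l}{f_v^*\alpha_v}\Bigr)_{0\le l\le n},\qquad h_v=\alpha_v(P_v).
\]
Here functions are restricted to $T$, and $\alpha_v$ is applied to each column of $P_v$. The function $\phi_{v0}$ lies in $H^0(D_v)$, and for a leaf so do the entries of $s_v$. Moreover $s_vh_v=P_v$. Hence $\iota(O)\subseteq Z$ and $\pi\circ\iota$ is the identity.

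Let $Z^\circ\subseteq Z$ be the open set on which $\pi$ takes values in $O$ and every triple $(\psi_v,c_v,c'_v)$ lies in $\cN^\circ_{|v|}$. It contains $\iota(O)$, so it remains to show that $\pi$ is injective on $Z^\circ$. At each $x\in T$, the matrix $P_v(x)=s_v(x)h_v(x)$ is nonzero. So $s_v(x)$ is the unique generator of its column space on which $\alpha_v$ takes the value $1$, and $h_v=\alpha_v(P_v)$. Then (E3) and (E2) determine all the $\psi_v$, and Lemma \ref{lem:node} determines all the $c_v$ and $c'_v$.
\end{proof}

\subsection{Local dimensions}
Let $Z_i$ be defined by those equations among (E1)--(E4) which involve only the blocks $0,\dots,i$.

\begin{lemma}\label{lem:localdim}
Hypothesis (ii) of Proposition \ref{prop:local} holds with
\[
 w_{2j}=w_{2j+1}=40m_j\quad(0\le j\le J),\qquad w_{2J+2}=w_{2J+3}=80ne.
\]
\end{lemma}

\begin{proof}
Fix $z\in\iota(\Sigma)$. All dimensions are taken at the images of $z$. To begin, $Z_0=R$ has dimension $9E$.

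Near $z$, all the triples occurring in a point of $Z_{2j+1}$ lie in the open sets of Lemma \ref{lem:node}. By that lemma and (E2), the triples of depth $j$ determine the earlier ones. Thus a neighbourhood of $z$ maps injectively to $(\cN_j^\circ)^{2^j}$, and
\[
 \dim Z_{2j+1}\le2^j\cdot16m_j^2/E=16m_j.
\]

For the remaining blocks, we bound the fibre of $Z_i\to Z_{i-1}$ through $z$. If $|v|=j$, then $\cO(D_v)$ is generated by the sections $1$ and $\phi_v\notin F^\flat$. So $h^0(D_v)\le4m_j^2/E$ by Lemma \ref{lem:dim}(i). Suppose that $j<J$. By Lemma \ref{lem:kernel}, condition (E2) forces $\psi_{v0}\in H^0(D_v)$ and then determines $\psi_{v1}$. Hence
\[
 \dim Z_{2j+2}\le16m_j+2^j\cdot4m_j^2/E=40m_{j+1}.
\]
In the same way, (E3) forces each entry of $s_v$ into $H^0(D_v)$, so
\[
 \dim Z_{2J+2}\le16e+4(n+1)e\le24ne.
\]

Finally, keep $s_v$ equal to its value at $z$, and suppose that $P=s_vh_v$ satisfies (E4). Then $h_v=\alpha_v(P)$ is determined by $P$ and has entries in $A$. The entries of $P-s_vh_v$, viewed as functions on $C$, lie in $H^0(\Delta+D_v)$ and vanish on $T$, so they are zero. Therefore $P\in\cR\cap\Pi$ and $f_P=f_v$. Such matrices form a fibre of $Y_1\to\cM$, which has dimension at most $\omega$. Counting the free variables $\tau_v$ as well and using \eqref{eq:omega}, we obtain
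\[
 \dim Z_{2J+3}\le24ne+q(3\omega+1)\le74ne.\qedhere
\]
\end{proof}

\section{Putting everything together}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{thm:new}]
We apply Proposition \ref{prop:local} to $W=Y^q$, with $\delta=5d$ and $w=w_{2J+3}=80ne$. Its hypotheses hold by Lemmas \ref{lem:iso} and \ref{lem:localdim}. To estimate the binomial coefficients, we use $\binom{a+b}{b}\le(3(1+a/b))^b$.

For $i=2j+1$ with $j\le J$, and for $i=2j+2$ with $j<J$, we have $N_i=18E\cdot2^j$ and $w_{i-1}=40E/2^j$. Hence
\[
 \binom{N_i+w_{i-1}}{w_{i-1}}\le(6\cdot4^j)^{40E/2^j}\le2^{40E(2j+3)/2^j}.
\]
Since $\sum_{j\ge0}(2j+3)2^{-j}=10$, the product of all these factors is at most $2^{800E}$.

By \eqref{eq:omega}, the total number of variables satisfies
\[
 N\le54Eq+27(n+1)Eq+34ne\le142\,nq^2e,
\]
so $1+N/w\le3q^2$. Each of the two remaining binomial coefficients is at most $\binom{N+w}{w}\le(9q^2)^w$. The first factor in Proposition \ref{prop:local} is at most $(375\,dq^2)^{3w}$. As $81\cdot375^3<2^{32}$, we deduce from \eqref{eq:kunneth} that
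\[
 b_c(\cM)^q\le2^{800qe}\bigl(2^{32}d^3q^{10}\bigr)^{80ne}.
\]
Now $q\le2^{q-1}$, so $2^{32}d^3q^{10}\le(2^{32}d^3)^q$. Taking $q$-th roots gives
\[
 b_c(\cM)\le2^{800e}(2^{32}d^3)^{80ne}\le(2^{14}d)^{240ne}.
\]
This proves Theorem \ref{thm:new}, and with it Theorem \ref{thm:A}.
\end{proof}

\part{Sharpness and pencils}

\section{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $m=\lfloor n/d\rfloor$, so that $n/2\le md\le n$. We work in a linear subspace $\PP^{md}\subseteq\PP^n$, with coordinates $x_0$ and $x_{ij}$ for $1\le i\le m$ and $1\le j\le d$. Choose a squarefree polynomial $Q\in k[t]$ of degree $de$. Let $X_1$ be defined by
\[
 x_{i1}x_{i2}\cdots x_{id}=Q\,x_0^d\qquad(1\le i\le m),
\]
and let $X_2=X_1\cap\{x_0=0\}$. Put $U=\Mor_e(\PP^1,X_1)\setminus\Mor_e(\PP^1,X_2)$.

A point of $U$ is represented by polynomials of degree at most $e$ with $x_0\ne0$. Comparing degrees in the equations shows that $x_0$ is constant and that every $x_{ij}$ has degree $e$. After scaling so that $x_0=1$, a point of $U$ is just a list of $m$ ordered factorizations of $Q$ into $d$ factors of degree $e$. Hence $U$ is a disjoint union of $\bigl((de)!/(e!)^d\bigr)^m$ tori of dimension $m(d-1)\ge1$.

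Since $(de)!/(e!)^d\ge(d!)^e\ge d^{de/2}$, we obtain $b_c(U)\ge2d^{ne/4}$. By excision,
\[
 b_c(U)\le b_c(\Mor_e(\PP^1,X_1))+b_c(\Mor_e(\PP^1,X_2)).
\]
So one of $X_1$ and $X_2$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Base point free pencils of degree $e$ correspond to the orbits of $\mathrm{PGL}_2$ on $\Mor_e(C,\PP^1)$, and every orbit has dimension three. If there are finitely many orbits, their number is therefore $\dim H^6_c(\Mor_e(C,\PP^1),\Ql)$. Apply Theorem \ref{thm:A} with $n=d=1$ and $X=\PP^1$.
\end{proof}

\end{document}
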